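\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}

\title{Manin's conjecture for \textit{T}-varieties with reduced fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

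\begin{document}

\begin{abstract}
We prove the Manin--Peyre conjecture over $\Q$, including equidistribution, for every split smooth projective $T$-variety of complexity one whose quotient pencil has reduced fibers. The proof works in any complexity when the Cox ring is given by squarefree equations attached to a hyperplane arrangement. In particular it applies to the projectivized cotangent bundle of every split smooth projective toric variety.
\end{abstract}

\maketitle

\section{Introduction}

Let a torus $T$ act faithfully on a normal variety $X$. One then speaks of a $T$-variety, and the codimension of a general orbit is called its complexity. Complexity zero is the toric case. Much of the toric dictionary survives in complexity one: a rational variety of this kind is swept out by a pencil of toric varieties, and its divisors and Cox ring can be read off from the pencil (see \cite{AH}, \cite{HS}, \cite{AP}, \cite{ADHL}).

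This paper is about rational points on such varieties. Let $X$ be a smooth projective rational variety over $\Q$ with big anticanonical class and Picard rank $\rho$. An adelic metric on $\omega_X^{-1}$ gives a height $H$ and a Tamagawa measure $\varpi$ on the space $X(\mathbf A)$ of adelic points. Manin's conjecture \cite{FMT}, in the form given by Peyre \cite{Pey95}, \cite{Pey03}, describes the points of bounded height outside a thin set. We say that \emph{the Manin--Peyre conjecture holds on} an open set $U\subset X$ if, for every adelic metric and every continuous function $\Phi$ on $X(\mathbf A)$,
\begin{equation}\label{eq:manin}
\lim_{B\to\infty}\frac1{B(\log B)^{\rho-1}}\sum_{P\in U(\Q),\ H(P)\le B}\Phi(P)=\alpha(X)\int_{X(\mathbf A)}\Phi\,d\varpi .
\end{equation}
The constant $\alpha(X)$ and the measure are recalled in Section \ref{sec:prelim}.

Suppose that $T=\mathbb G_m^{\dim X-1}$ and that the quotient is a map $X\dashrightarrow\PP^1_\Q$. Over $\overline\Q$, finitely many fibers fail to be prime divisors, and finitely many invariant prime divisors dominate $\PP^1$. We call $X$ \emph{split} if these divisors and the components of these fibers are defined over $\Q$. Our first result is the following.

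\begin{theorem}\label{thm:one}
Let $X$ be a split smooth projective $T$-variety of complexity one over $\Q$, and assume that the fibers of $X\dashrightarrow\PP^1$ are reduced. Then $-K_X$ is big and the Manin--Peyre conjecture holds on a dense invariant open subset of $X$.
\end{theorem}

The multiplicity of a fiber component is the order of its generic stabilizer \cite[Section 4]{HS}, so the hypothesis holds whenever all stabilizers are connected. There is no restriction on the dimension, the Picard rank or the number of special fibers.

For toric varieties the conjecture is a theorem of Batyrev and Tschinkel \cite{BT}, which Salberger reproved using torsors \cite{Sal}. In complexity one, a variety with $r$ special fibers has a Cox ring with $r-2$ relations, and earlier work has concentrated on a single relation. This includes many del Pezzo surfaces (see \cite{Der}), the diagonal equations of Blomer and Br\"udern \cite{BB}, and the spherical varieties of Blomer, Br\"udern, Derenthal and Gagliardi \cite{BBDG}. These works also allow certain non-reduced fibers. The Ch\^atelet surfaces of \cite{BBP} are a twisted analogue with four special fibers. For large $r$ we know of no earlier results apart from varieties with a bigger group action, as in \cite{CLT}.

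Our second result extends Theorem \ref{thm:one} to higher complexity. To state it we fix the following data:
\begin{itemize}
\item nonzero, pairwise non-proportional linear forms $L_1,\dots,L_r$ with integer coefficients in $a=(a_1,\dots,a_d)$, where $d\ge2$, whose only common zero is $0$;
\item a finite set $J=J_0\sqcup J_1\sqcup\dots\sqcup J_r$ with $J_1,\dots,J_r$ nonempty.
\end{itemize}
They define a ring
\begin{equation}\label{eq:cox}
R=\Q[a_1,\dots,a_d,\ x_j\ (j\in J)]\Big/\Big(L_i(a)-\prod_{j\in J_i}x_j,\quad 1\le i\le r\Big).
\end{equation}
A \emph{reduced arrangement variety} is a smooth projective geometrically integral variety $X$ over $\Q$ such that $\Pic X=\Pic X_{\overline\Q}\cong\Z^\rho$ and the Cox ring of $X$ is $R$, with the $x_j$ homogeneous and the $a_k$ homogeneous of one common degree. Rings of this shape come from torus actions of complexity $d-1$ whose quotient map to $\PP^{d-1}$ degenerates along hyperplanes \cite{HS}, \cite{HHW}.

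\begin{theorem}\label{thm:two}
Let $X$ be a reduced arrangement variety. Then $-K_X$ is big and the Manin--Peyre conjecture holds on the open set $U$ where no $x_j$ vanishes.
\end{theorem}

To count points one has to count simultaneous factorizations of $L_1(a),\dots,L_r(a)$. Matthiesen \cite{Mat} evaluated correlations of the divisor function along linear forms by the method of Green, Tao and Ziegler \cite{GT10}, \cite{GTZ}, and Browning and Matthiesen \cite{BM} applied that method to equations with norm forms. A height condition, however, confines each factor to a short range. This lowers the main term by a power of the logarithm, which a qualitative error term cannot absorb. We prove instead a level of distribution theorem (Theorem \ref{thm:level}), in which each modulus may be almost as large as the values of the forms and any power of the logarithm is saved. Its main inputs are the inverse theorem of Leng, Sah and Sawhney \cite{LSS} and the equidistribution theorem of Leng \cite{Leng}.

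We do not treat non-reduced fibers, so the conjecture for arbitrary $T$-varieties of complexity one is not settled here. In higher complexity the hypothesis cannot simply be dropped: on the hypersurface $\sum x_iy_i^2=0$ in $\PP^3\times\PP^3$ a Zariski dense thin set has to be removed \cite{BHB}. We illustrate the results with conic bundles and with toric vector bundles.

\section{Preliminaries on Cox rings and heights}\label{sec:prelim}

We first check that Theorem \ref{thm:one} is a special case of Theorem \ref{thm:two}.

\begin{lemma}
A variety $X$ as in Theorem \ref{thm:one} is a reduced arrangement variety with $d=2$, and the divisors $x_j=0$ are invariant.
\end{lemma}
\begin{proof}
Let $a_1,a_2$ be a basis of the pencil. Choose $r\ge2$ fibers $L_i(a)=0$ over rational points, including all fibers that are not prime. Let $x_j$, $j\in J_i$, be the canonical sections of the components of the $i$-th fiber. Let $x_j$, $j\in J_0$, be those of the invariant prime divisors dominating $\PP^1$. They are defined over $\Q$. As the fibers are reduced, we can scale them so that $L_i(a)=\prod_{J_i}x_j$.

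Since $X$ is rational, its geometric Picard group is free of finite rank. By \cite[Theorem 1.3]{HS} (see also \cite{AP}), the $x_j$ generate the Cox ring over $\overline\Q$, and the relations are generated by the linear relations among the $r$ fibers. Hence the degrees of the $x_j$ generate $\Pic X_{\overline\Q}$, and the map from $R$ to the Cox ring of $X$ is an isomorphism over $\overline\Q$, and so over $\Q$.
\end{proof}

\begin{example}
Blow up $\PP^1\times\PP^1$ in $r\ge3$ rational points with distinct first coordinates, some on $\PP^1\times0$ and the others on $\PP^1\times\infty$, with at least one on each. The result is a conic bundle with $K^2=8-r$ and connected automorphism group $\mathbb G_m$. Its Cox ring has the equations $x_iy_i=L_i(a)$ and two free variables. Theorem \ref{thm:one} gives an asymptotic formula of order $B(\log B)^{r+1}$ away from the singular fibers and the two sections.
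\end{example}

From now on $X$ is a reduced arrangement variety. Let $\cY$ be the affine scheme over $\Z$ given by the equations in \eqref{eq:cox}, and let $Y=\cY_\Q$. The projection $Y\to\mathbb A^d$ is flat and its generic fiber is the product of a split torus and an affine space. So $Y$ is an integral, rational complete intersection of dimension $d+|J|-r$.

Write $D_j=\deg x_j$ and $D=\deg a_k$. The $x_j$ generate $R$, so the $D_j$ generate the effective cone. They are nonzero, since $x_j$ is not constant. Let $S\cong\mathbb G_m^\rho$ be the torus with character group $\Pic X$. The universal torsor is an $S$-torsor
\[ \pi\colon Y^\circ\to X, \]
where $Y\setminus Y^\circ$ is the zero set of the monomials in the $x_j$ of a fixed very ample degree \cite[Section 1.6]{ADHL}. A very ample class has no fixed component, so for each $j$ one of these monomials does not involve $x_j$. Note also that $X$ is stably rational, so the Brauer group plays no role in Peyre's constant.

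Choose one index $j_i\in J_i$ for each $i\ge1$, and let $J'$ be the set of remaining indices in $J_1\cup\dots\cup J_r$. The residue form $\omega$ of the complete intersection vanishes nowhere on the smooth variety $Y^\circ$. Where all $x_j$ are nonzero it is
\begin{equation}\label{eq:omega}
\omega=\pm\, da_1\wedge\dots\wedge da_d\wedge\bigwedge_{j\in J'}\frac{dx_j}{x_j}\wedge\bigwedge_{j\in J_0}dx_j .
\end{equation}
Its degree is the anticanonical class, which is therefore
\[ \kappa=dD+\sum_{j\in J_0}D_j=\frac dr\sum_{j\notin J_0}D_j+\sum_{j\in J_0}D_j . \]
All coefficients are positive, so $\kappa$ is big. Put $V=\operatorname{Hom}(\Pic X,\R)$, with the Lebesgue measure given by the dual lattice. An element $u\in V$ defines $e^u\in S(\R)$. By definition
\[ \alpha(X)=\frac1{(\rho-1)!}\int_{\{u\,:\,\langle u,D_j\rangle\ge0\text{ for all }j\}}e^{-\langle u,\kappa\rangle}\,du . \]

We describe heights and measures on the torsor as in \cite{Sal}. Dividing $\omega$ by the standard invariant form on $S$ trivializes $\pi^*\omega_X$. Let $\theta$ be the dual section and put $H_v(y)=\|\theta(y)\|_v^{-1}$ for $y\in Y^\circ(\Q_v)$. Then $H_v(ty)=|\kappa(t)|_vH_v(y)$, and $H(\pi(y))=\prod_vH_v(y)$ for rational $y$. The local Tamagawa measure $\varpi_v$ is characterized by
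\begin{equation}\label{eq:fibre}
\int_{Y^\circ(\Q_v)}\phi\,H_v^{-1}|\omega|_v=\int_{X(\Q_v)}\int_{S(\Q_v)}\phi(ty)\,d^\times t\;d\varpi_v(\pi(y)),
\end{equation}
where $d^\times t=\prod dt_k/|t_k|_v$. The group $S(\Z_p)$ has volume $(1-1/p)^\rho$, and
\[ \varpi=\varpi_\infty\times\prod_p(1-1/p)^\rho\varpi_p . \]

\begin{lemma}\label{lem:domain}
There are compact open sets $\cF_p\subset\cY(\Z_p)\cap Y^\circ(\Q_p)$ with the following properties.
\begin{enumerate}
\item Every fiber of $\cF_p\to X(\Q_p)$ is one orbit of $S(\Z_p)$.
\item For large $p$ we have $H_p=1$ on $\cF_p$, and $\cF_p$ contains every point of $\cY(\Z_p)$ at which at most one $x_j$ is divisible by $p$.
\item Every point of $X(\Q)$ has exactly $2^\rho$ rational lifts in $\cF=\prod_p\cF_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Away from finitely many primes the torsor spreads out over a projective model, $\theta$ is a generator, and the metric comes from the model. For such $p$ let $\cF_p$ consist of the points at which one of the monomials above is a unit. This gives (1) and (2).

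For the other primes, the torsor is Zariski locally trivial and $X(\Q_p)$ is compact and totally disconnected. So there is a continuous section $X(\Q_p)\to Y^\circ(\Q_p)$. Multiply it by a high power of $\lambda(p)$, where the cocharacter $\lambda$ is positive on all $D_j$, to make it integral. Let $\cF_p$ be the $S(\Z_p)$-saturation of its image. Finally (3) follows from (1) and unique factorization in $\Z$.
\end{proof}

\section{Divisor sums and nilsequences}\label{sec:nil}

In this section and the next, $N$ is large and $\cL=\log N$. We fix $\eta>0$ and $k\ge1$, and implied constants may depend on all fixed parameters. We write $\tau$ for the divisor function and $\mu$ for the M\"obius function.

\begin{definition}
A \emph{divisor sum} is a function $f(n)=\sum_{m\mid n}\beta(m)$, where $\beta$ is supported on $1\le m\le N^{1-\eta}$ and $|\beta(m)|\le(\tau(m)\cL)^k$.
\end{definition}

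Such a function is even and periodic, so it extends to $\Zh$. The usual bounds for moments of $\tau$ give, for each fixed $t$,
\begin{equation}\label{eq:moment}
\sum_{0<|n|\le N}|f(n)|^t\ll N\cL^{O(1)} .
\end{equation}

Let $c_h$ be the Ramanujan sum. Since $1_{m\mid n}=m^{-1}\sum_{h\mid m}c_h(n)$, we have
\begin{equation}\label{eq:ram}
f=\sum_h\hat f(h)c_h,\qquad \hat f(h)=\sum_{h\mid m}\frac{\beta(m)}m\ll\cL^{O(1)}\frac{\tau(h)^k}h .
\end{equation}
Put $Q=\exp(\sqrt{\cL})$ and write $f=f^\sharp+f^\flat$, where $f^\sharp$ collects the terms with $h\le Q$. The identity $c_h(n)=\sum_{e\mid(h,n)}e\mu(h/e)$ and \eqref{eq:ram} show that $f^\sharp$ and $f^\flat$ are again divisor sums, with a larger $k$.

The mean of $c_h$ on a residue class modulo $q$ is zero unless $h\mid q$. So $f^\flat$ has mean zero on every class modulo $q\le Q$. Counting the multiples of each $m$ with error $O(1)$, we obtain
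\begin{equation}\label{eq:flat}
\sum_{n\in P}f^\flat(n)\ll N^{1-\eta}\cL^{O(1)}
\end{equation}
for every finite progression $P$ with common difference at most $Q$. Our aim is to upgrade this to a bound for Gowers norms.

We use the standard terminology of \cite{GT12a} and \cite{LSS}. A nilsequence is a function $\psi(n)=\Psi(g(n)\Gamma)$, where $G/\Gamma$ is a nilmanifold with a filtration $(G_j)$ and a rational Mal'cev basis, $g$ is a polynomial sequence and $\Psi$ is Lipschitz. The lower central series is $G=G_{(1)}\supset G_{(2)}\supset\cdots$. A horizontal character is a continuous homomorphism $\chi\colon G\to\R$ with $\chi(\Gamma)\subset\Z$, and its size is measured in Mal'cev coordinates. If $G$ has step at most $s$, then $\Psi$ has vertical frequency $\xi\colon G_{(s)}\to\R$ if $\Psi(zx)=e^{2\pi i\xi(z)}\Psi(x)$ for $z\in G_{(s)}$. For a polynomial $p(n)=\sum_jp_j\binom nj$ we put $\|p\|_{C^\infty[M]}=\max_{j\ge1}M^j\|p_j\|_{\R/\Z}$.

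We quote two theorems.

\begin{theorem}[{\cite[Theorem 1.2]{LSS}}]\label{thm:inverse}
Let $0<\delta<1/2$, and let $F$ be a $1$-bounded function on $[M]$ with $\|F\|_{U^{s+1}[M]}\ge\delta$. Then $|\E_{n\in[M]}F(n)\psi(n)|\ge e^{-W}$ for a $1$-bounded nilsequence $\psi$ of degree $s$, of dimension at most $W$, and of complexity and Lipschitz norm at most $e^W$. Here $W\ll_s(\log(2/\delta))^{O_s(1)}$.
\end{theorem}

\begin{theorem}[{\cite{Leng}, see also \cite[Section 5]{LSS}}]\label{thm:leng}
Let $G$ have step at most $s$ and let $\Psi$ have vertical frequency $\xi$. Suppose that the complexity, the Lipschitz norm and the size of $\xi$ are at most $K$, where $K>10$. Put $K'=K^{C(\dim G)^C}$, where $C$ is large in terms of the degree. If $M\ge K'$ and $|\E_{n\in[M]}\Psi(g(n)\Gamma)|\ge1/K$, then there are at most $\dim G$ horizontal characters $\chi_i$ of size at most $K'$ such that
\[ \|\chi_i\circ g\|_{C^\infty[M]}\le K'\qquad\text{and}\qquad \xi(G'_{(s)})=0,\quad\text{where }G'=\bigcap_i\ker\chi_i . \]
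\end{theorem}

For $s=1$ this is Weyl's inequality. We also use the routine operations on nilmanifolds: products, translations, passage to rational subgroups and quotients, and uniform approximation of $\Psi$ within $1/K$ by a sum of functions with vertical frequencies. Each of them turns bounds $K$ into bounds of the shape $K'$. The same is true for the period of a $K$-rational polynomial sequence modulo $\Gamma$. These bounds are proved in the appendices of \cite{Leng}; see also \cite[Appendix B]{LSS}.

Call a quantity \emph{tame} if it is at most $\exp((\log\cL)^{O(1)})$. Call a nilsequence tame if it has degree $O(1)$, dimension $(\log\cL)^{O(1)}$, and tame complexity and Lipschitz norm. A bounded number of the operations above preserves tameness. In the rest of this section $K$ denotes a tame quantity, which may change from one occurrence to the next. Note that $K<Q$ for large $N$.

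The next proof follows the Type I argument of Green and Tao \cite{GT12b}, with Leng's induction on the step replacing their factorization theorem.

\begin{proposition}\label{prop:typeI}
Let $f$ be a divisor sum, $P\subset[1,N]$ a progression and $\psi$ a tame nilsequence. If $|\sum_{P}f\psi|\ge N/K$, then $|\sum_{P'}f|\ge N/K$ for some progression $P'\subset P$ with tame common difference.
\end{proposition}
\begin{proof}
By \eqref{eq:moment} and Cauchy--Schwarz we have $|P|\ge N/K$, so the common difference $q$ of $P$ is tame. We induct on the step $s$ of $G$. If $s=0$ then $\psi$ is constant and we are done. For $s\ge1$ we may assume that $g(0)=1$, after translating $\Psi$. By approximation and the pigeonhole principle we may also assume that $\Psi$ has a tame vertical frequency $\xi$.

We have $\sum_Pf\psi=\sum_m\beta(m)S_m$, where
\[ S_m=\sum_{x\,:\,mx\in P}\psi(mx),\qquad |S_m|\le KN/m . \]
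A dyadic decomposition and Cauchy--Schwarz give $M\le N^{1-\eta}$ with $\sum_{M\le m<2M}|S_m|^2\ge N^2/(KM)$. Hence $|S_m|\ge N/(KM)$ for at least $M/K$ values of $m\in[M,2M)$. For such $m$ the sum $S_m$ runs over $x=x_m+q_my$ with $1\le y\le Y_m$, where
\[ q_m\mid q,\qquad |x_m|\le KN/M,\qquad N/(KM)\le Y_m\le N/M . \]
Since $Y_m\ge N^\eta/K$, Theorem \ref{thm:leng} applies to $y\mapsto g(m(x_m+q_my))$. The number of possible tuples of characters is tame. So one tuple $(\chi_i)$ serves for at least $M/K$ values of $m$.

Let $\chi$ be one of these characters and write $\chi(g(n))=\sum_{j=1}^b\theta_jn^j$. For the chosen $m$ and $i\ge1$, the coefficient of $y^i$ in $b!\,\chi(g(m(x_m+q_my)))$ is within $K(M/N)^i$ of an integer. Substituting $y=(x-x_m)/q_m$ gives
\[ \|b!\,q^b\theta_jm^j\|_{\R/\Z}\le K(M/N)^j\qquad(1\le j\le b). \]
We claim that $\|q'\theta_j\|_{\R/\Z}\le KN^{-j}$ for a tame integer $q'\ge1$. We use \cite[Lemma 4.5]{GT12a}: if $\delta<1/2$ and $M\ge\delta^{-C}$, and a polynomial $p$ of bounded degree lies in an arc of length $\epsilon\le\delta/2$ modulo one for a proportion $\delta$ of the integers in $[2M]$, then $\|q''p\|_{C^\infty[2M]}\le\epsilon\delta^{-C}$ for some $1\le q''\le\delta^{-C}$. Take $p(m)=b!\,q^b\theta_jm^j$, $\delta=1/K$ and $\epsilon=K(M/N)^j\le N^{-\eta/2}$. The leading coefficient of $p$ gives the claim if $M\ge\delta^{-C}$. Otherwise $M$ is tame, and $q'=b!\,q^bm^j$ works.

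Replacing the $\chi_i$ by tame multiples, we therefore have
\[ \|\chi_i\circ g\|_{C^\infty[N]}\le K . \]
This does not change $G'=\bigcap\ker\chi_i$, which is a normal subgroup with $\xi(G'_{(s)})=0$.

Write $\boldsymbol\chi=(\chi_i)$ and $g(n)=\prod_jg_j^{\binom nj}$ with $g_j\in G_j$. The vector $\boldsymbol\chi(g_j)$ is within $KN^{-j}$ of an integer vector $w_j$. The subspace $\boldsymbol\chi(G_j)$ is spanned by tame integer vectors, so it contains $w_j$ when $N$ is large. By Cramer's rule we can choose a $K$-rational $\gamma_j\in G_j$, and $\varepsilon_j\in G_j$ within $KN^{-j}$ of the identity, such that $\boldsymbol\chi(\gamma_j)=w_j$ and $\boldsymbol\chi(\varepsilon_j)=\boldsymbol\chi(g_j)-w_j$. Put
\[ \varepsilon(n)=\prod_j\varepsilon_j^{\binom nj},\qquad \gamma(n)=\prod_j\gamma_j^{\binom nj},\qquad g'=\varepsilon^{-1}g\gamma^{-1}. \]
Then $g'$ is a polynomial sequence in $G'$. On $[N]$ the sequence $\varepsilon$ has tame size and moves by at most $K/N$ at each step, and $\gamma(n)\Gamma$ has tame period.

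Cut $P$ into a tame number of progressions. We arrange that on each of them $\gamma(n)\Gamma=\gamma_0\Gamma$ for a tame rational $\gamma_0$, and that $\varepsilon(n)$ is as close to a constant $\varepsilon_0$ as the reciprocal of any prescribed tame quantity. Then $\psi(n)$ is correspondingly close to
\[ \psi'(n)=\Psi\big(\varepsilon_0\gamma_0\cdot\gamma_0^{-1}g'(n)\gamma_0\,\Gamma\big). \]
By \eqref{eq:moment} the total error can be made less than half of $|\sum_Pf\psi|$. So $|\sum f\psi'|\ge N/K$ on one of the pieces. The function $z\mapsto\Psi(\varepsilon_0\gamma_0z\Gamma)$ on $G'$ is invariant under $G'_{(s)}$. Thus $\psi'$ is a tame nilsequence on $G'/G'_{(s)}$, which has step at most $s-1$, and the induction hypothesis applies.
\end{proof}

Let $\ell$ be a prime with $2N<\ell\le4N$, and regard functions on $[-N,N]\cap\Z$ as functions on $\F_\ell$. Norms on $\F_\ell$ refer to the probability measure. We recall the generalized von Neumann inequality \cite{GT10}, \cite[Theorem 2.3]{GW}. If $t\ge2$ and the linear forms $\lambda_1,\dots,\lambda_t$ over $\F_\ell$ are pairwise independent, then
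\begin{equation}\label{eq:vn}
\Big|\E_a\prod_{i=1}^tF_i(\lambda_i(a))\Big|\le\|F_1\|_{U^t}\prod_{i\ge2}\|F_i\|_\infty .
\end{equation}
We will truncate unbounded functions using
\begin{equation}\label{eq:trunc}
\|F1_{|F|>W}\|_t\le\|F\|_{2t}^2/W .
\end{equation}

\begin{proposition}\label{prop:gowers}
Let $f$ be a divisor sum, $P\subset[-N,N]$ a progression and $F=f^\flat1_{P\setminus\{0\}}$. Then $\|F\|_{U^s(\F_\ell)}\ll\cL^{-A}$ for all fixed $s\ge2$ and $A>0$.
\end{proposition}

One cannot apply Theorem \ref{thm:inverse} directly to a truncation of $F$, because the truncation error would exceed the correlation obtained. We apply it to dual functions, which are bounded. This is the device that Manners calls stashing \cite{Man}.

\begin{proof}
Suppose that $\|F\|_{U^s}\ge\cL^{-A}$ with $N$ large, and put $t=2^s$. For functions $b_\sigma$ indexed by the nonzero $\sigma\in\{0,1\}^s$, let
\[ \Lambda(b)=\E_{x\in\F_\ell,\ h\in\F_\ell^s}\ F(x)\prod_{\sigma\ne0}b_\sigma(x+\sigma\cdot h). \]
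Then $\|F\|_{U^s}^t$ is a value of $\Lambda$ in which each $b_\sigma$ is $F$ or $\overline F$. By H\"older's inequality, \eqref{eq:moment} and \eqref{eq:trunc}, truncating all $b_\sigma$ at $W$ changes this value by at most $\cL^{O(1)}/W$. Taking for $W$ a large power of $\cL$ and rescaling, we find $1$-bounded functions $b_\sigma$ with $|\Lambda(b)|\ge1/K$.

Fix $\sigma$ and write $\Lambda(b)=\E_y\,b_\sigma(y)F^*(y)$, where $F^*$ depends only on the other functions. The point $y-\sigma\cdot h$ is uniformly distributed for fixed $y$, so $\|F^*\|_\infty\le\|F\|_1\le K$. Cauchy--Schwarz gives $\|F^*\|_2^2\ge1/K$. But $\|F^*\|_2^2$ is the value of $\Lambda$ with $\overline{F^*}$ in place of $b_\sigma$. The forms $\sigma'\cdot h$ with $\sigma'\ne0$ are pairwise independent, so \eqref{eq:vn}, applied for each fixed $x$, yields
\[ 1/K\le\|F^*\|_2^2\le\|F\|_1\|F^*\|_{U^t} . \]
Cut $\F_\ell$ into three intervals of about equal length. On one of them, say $I$, we have $\|F^*1_I\|_{U^t}\ge1/K$. Cubes in $I$ modulo $\ell$ are cubes in $\Z$, so Theorem \ref{thm:inverse} applies to $F^*/K$ on $I$. It gives a tame $1$-bounded nilsequence $\psi$ with $|\E\,F^*1_I\psi|\ge1/K$. In other words, we may replace $b_\sigma$ by $1_I\psi$ and keep $|\Lambda(b)|\ge1/K$.

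Do this for each $\sigma$ in turn, and then fix a value of $h$ for which the average over $x$ is at least $1/K$ in modulus. Cut $[-N,N]\setminus\{0\}$ into $O(1)$ intervals, on each of which every factor $b_\sigma(x+\sigma\cdot h)$ is zero or a translate of a nilsequence. On one of them $F$ correlates with the product, which is a tame nilsequence. As $f^\flat$ is even, we may assume that this interval is positive. Proposition \ref{prop:typeI}, applied to $f^\flat$, now contradicts \eqref{eq:flat}.
\end{proof}

\section{Divisors of linear forms}\label{sec:level}

For $e\in\Z_{\ge0}^r$ let $\delta_p(e)$ be the measure of the set of $a\in\Z_p^d$ with $p^{e_i}\mid L_i(a)$ for all $i$. Let $\|e\|$ be the sum of the two largest entries of $e$. Choose an integer $\Delta\ge1$ such that the forms are pairwise independent modulo every prime $p\nmid\Delta$. Keeping only two of the conditions, we get
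\begin{equation}\label{eq:delta}
\delta_p(e)\ll p^{-\|e\|}.
\end{equation}
If $p\nmid\Delta$ and $e$ has at most one nonzero entry, then $\delta_p(e)=p^{-\|e\|}$.

Lattice point arguments, as in \cite{Dan}, handle the conditions $m_i\mid L_i(a)$ for $d=2$ when the product of the moduli is below $N^2$. The next theorem restricts each modulus separately.

\begin{theorem}\label{thm:level}
Fix $q\ge1$ and $A>0$. Let $f_1,\dots,f_r$ be divisor sums, $\cB\subset[-N,N]^d$ a box and $a_0\in\Z^d$. Then
\[ \sum_{\substack{a\in\cB\cap(a_0+q\Z^d)\\ L_1(a)\cdots L_r(a)\ne0}}\ \prod_{i}f_i(L_i(a))=\vol(\cB)\int_{a_0+q\Zh^d}\prod_if_i(L_i(a))\,da+O(N^d\cL^{-A}). \]
\end{theorem}
\begin{proof}
By adding forms with $f_i=1$, we may assume that every coordinate $a_k$ is proportional to some $L_i$. By increasing $N$ by a constant factor, we may assume that $|L_i|\le N$ on $\cB$. The range of summation is then given by conditions $L_i(a)\in P_i\setminus\{0\}$, for progressions $P_i\subset[-N,N]$. The sum is unchanged if it is taken over $\F_\ell^d$.

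Replace the $f_i$ by the $f_i^\sharp$ one at a time. Each replacement produces an error in which one factor is $F=f_i^\flat1_{P_i\setminus\{0\}}$. Truncate the other factors at $W$. By H\"older's inequality, \eqref{eq:moment}, \eqref{eq:trunc} and \eqref{eq:vn}, the error is
\[ \ll N^d\big(\cL^{O(1)}W^{-1}+W^{r-1}\|F\|_{U^r}\big). \]
This is $O(N^d\cL^{-A})$ by Proposition \ref{prop:gowers}, if $W$ is a large power of $\cL$.

Now expand the $f_i^\sharp$. Each product $\prod_ic_{h_i}(L_i(a))$ that occurs has period and modulus at most $Q^r$. Its sum over our range is therefore $\vol(\cB)\,\sigma(h)+O(N^{d-1}Q^{O(1)})$, where
\[ \sigma(h)=\int_{a_0+q\Zh^d}\prod_ic_{h_i}(L_i(a))\,da . \]
These errors are negligible in total, since $Q=N^{o(1)}$.

It remains to restore the terms with $\max h_i>Q$ in $\sum_h\sigma(h)\prod_i\hat f_i(h_i)$. We have $\sigma(h)=\prod_p\sigma_p(e)$, where $e_i=v_p(h_i)$. For $m\ge1$,
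\[ c_{p^m}(n)=p^m1_{p^m\mid n}-p^{m-1}1_{p^{m-1}\mid n}. \]
Together with \eqref{eq:delta} this gives $p^{-\sum e_i}\sigma_p(e)\ll p^{-\|e\|}$. If $p\nmid q\Delta$, then $\sigma_p(0)=1$, and $\sigma_p(e)=0$ for $\|e\|=1$. Hence
\[ \sum_h\operatorname{lcm}(h)^{1/4}\,|\sigma(h)|\prod_i\frac{\tau(h_i)^k}{h_i}\ll\prod_p\big(1+O(p^{-3/2})\big)\ll1 . \]
By \eqref{eq:ram} the missing terms add up to $O(\cL^{O(1)}Q^{-1/4})$, which is acceptable.
\end{proof}

We record how the resulting main terms are summed. Let $J'$ be as in Section \ref{sec:prelim}. For $x'\in(\Z\setminus\{0\})^{J'}$ put
\[ m_i=\prod_{j\in J_i\cap J'}|x_j|,\qquad \delta(x')=\prod_p\delta_p\big(v_p(m_1),\dots,v_p(m_r)\big). \]
Thus $\delta(x')$ is the density of those $a$ with $m_i\mid L_i(a)$ for all $i$. Fix a multiple $q$ of $\Delta$. The \emph{core} of $x'$ is the vector $s$ in which $s_j$ is the part of $|x_j|$ made of primes that divide $q$ or divide at least two coordinates of $x'$.

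\begin{lemma}\label{lem:core}
The sum of $\delta(s)$ over all cores converges. For fixed $C$ and arbitrary $X_j>0$, the sum of $\delta(x')$ over the $x'$ with core $s$ and $X_j\le|x_j|\le CX_j$ is $O(\delta(s))$.
\end{lemma}
\begin{proof}
The first sum is an Euler product. At most $(n+1)^{|J|}$ vectors of valuations of $s$ lead to $\|e\|=n$. If $p\nmid q$, a nonzero vector of valuations has at least two nonzero entries, so $\|e\|\ge2$. By \eqref{eq:delta} every Euler factor is finite, and it is $1+O(p^{-2})$ for $p\nmid q$.

For the second claim write $|x_j|=s_jt_j$. Then $\delta(x')=\delta(s)/\prod t_j$, and the sum of $1/t$ over the integers in an interval $[Y,CY]$ is bounded independently of $Y>0$.
\end{proof}

\section{Counting points}\label{sec:count}

Let $\cY^*$ be the set of points of $\cY(\Z)$ at which no $x_j$ vanishes. Call such a point \emph{$E$-bad} if some prime $p>E$ divides two of the $x_j$. We write $z=(x_j)_{j\in J_0}$. Points of $\cY^*$ correspond to triples $(a,x',z)$ in which $x'$ and $z$ have nonzero coordinates and $m_i\mid L_i(a)\ne0$ for all $i$.

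\begin{proposition}\label{prop:upper}
Let $X_j\ge1$ for $j\in J$, and let $E\ge1$. Let $N$ and $N_*$ be the largest and the smallest of the $r$ products $\prod_{j\in J_i}X_j$, and put $Z=\prod_{j\in J_0}X_j$. The number of points of $\cY^*$ with $X_j\le|x_j|<2X_j$ for all $j$ is
\[ \ll ZN^d(N_*/N)^{1/4}. \]
The number of $E$-bad points among them is $\ll ZN^dE^{-1/4}$.
\end{proposition}
\begin{proof}
Here we put $\cL=\log3N$. All the points have $|a|\ll N$. By Cauchy--Schwarz and the moment bounds for $\tau$, there is a constant $C$ such that, over any set of $O(\epsilon ZN^d)$ pairs $(a,z)$, the number of points is
\begin{equation}\label{eq:crude}
\ll ZN^d\epsilon^{1/2}\cL^C .
\end{equation}
One of the forms is $O(N_*)$, so we may take $\epsilon=N_*/N$. If $p$ divides two of the $x_j$, then $p$ divides two of the nonzero integers $L_i(a)$, $z_j$, or $p^2$ divides one of them. This happens for $O(ZN^d/p^2)$ pairs $(a,z)$. So for the $E$-bad points we may take $\epsilon=1/E$. These bounds prove the proposition for bounded $N$. They also prove the first claim if $N_*/N\le\cL^{-4C}$, and they take care of the primes $p>\max(E,\cL^{4C})$ in the second.

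For the remaining cases choose $j_i\in J_i$ with $X_{j_i}$ maximal. Then $m_i\ll N^{1-1/|J|}$. Let $f_i(n)$ be the number of tuples $(x_j)_{j\in J_i\cap J'}$ in the given ranges with $m_i\mid n$. It is a divisor sum with $\eta=1/(2|J|)$. By Theorem \ref{thm:level} and Lemma \ref{lem:core}, the number of points with $a$ in a box $\cB$ is
\[ \ll Z\big(\vol(\cB)+N^d\cL^{-A}\big). \]
The possible $a$ are covered by $O((N/N_*)^{d-1})$ boxes of side $N_*$. If $N_*/N>\cL^{-4C}$ and $A$ is large, the total is $O(ZN^{d-1}N_*)$. This proves the first claim.

Finally let $E<p\le\cL^{4C}$, and require $p$ to divide two given variables. For a variable in $J_0$ this saves a factor $1/p$. For a variable in $J'$ it restricts the tuples counted by $f_i$. For the variable $x_{j_i}$ it replaces $m_i$ by $pm_i$. In each case Theorem \ref{thm:level} still applies. We bound the main term as in Lemma \ref{lem:core}, with $p$ included in the cores. Only the Euler factor at $p$ changes. If $n$ of the two variables lie outside $J_0$, all its terms have $\|e\|\ge n$, so it is $O(p^{-n})$. The number of points is thus $O(ZN^d(p^{-2}+\cL^{-A}))$. With $A=8C$, the sum over $p$ is $O(ZN^d/E)$.
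\end{proof}

We now rescale the integral points by $S(\R)$, in the spirit of Peyre's approach with all heights \cite{Pey21}. For $u\in V$ define a measure on $Y(\R)\times\cY(\Zh)$ by
\[ \nu_u(\phi)=e^{-\langle u,\kappa\rangle}\sum_{y\in\cY^*}\phi(e^{-u}y,\,y). \]
Put $X_j=e^{\langle u,D_j\rangle}$ and $N=e^{\langle u,D\rangle}$. Then $e^{-u}y$ has coordinates $a/N$ and $x_j/X_j$, and
\[ \prod_{j\in J_i}X_j=N\quad(1\le i\le r),\qquad e^{\langle u,\kappa\rangle}=N^d\prod_{j\in J_0}X_j . \]

\begin{lemma}\label{lem:tight}
Fix a compact subset of $Y(\R)$. Uniformly in $u\in V$, the mass of $\nu_u$ over this set is $O(1)$. The points with $|x_j|\le\epsilon X_j$ for some $j$ contribute $O(\epsilon^{1/8})$, and the $E$-bad points contribute $O(E^{-1/8})$.
\end{lemma}
\begin{proof}
Divide the points into boxes $X_j'\le|x_j|<2X_j'$, where the $X_j'\ll X_j$ are powers of two. Use primes for the quantities attached to such a box, and put $\vartheta=\min_jX_j'/X_j$. Since $N'\ll N$, and $N_*'/N\ll X_j'/X_j$ for all $j\notin J_0$, we have
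\[ Z'N'^d(N_*'/N')^{1/4}\ll e^{\langle u,\kappa\rangle}\vartheta^{1/4}. \]
So by Proposition \ref{prop:upper} the box has mass $O(\vartheta^{1/4})$. Taking the geometric mean of the two bounds there, its $E$-bad points have mass $O(\vartheta^{1/8}E^{-1/8})$. The number of boxes with $\vartheta\asymp2^{-n}$ is $O((n+1)^{|J|})$. Summing over $n\ge0$ gives all three claims.
\end{proof}

Let $\omega_v$ be the measure $|\omega|_v$, carried by the locus where no $x_j$ vanishes. By \eqref{eq:omega},
\[ \omega_p(\cY(\Z_p))=\int_{\Z_p^{J'}}\delta_p\big(v_p(m_1),\dots,v_p(m_r)\big)\prod_{j\in J'}|x_j|_p^{-1}\,dx' . \]
For $p\nmid\Delta$ the integrand equals $1$ unless $p$ divides two coordinates. As in Lemma \ref{lem:core}, the integral is always finite and is $1+O(p^{-2})$. So $\nu=\omega_\infty\times\prod_p\omega_p$ is a well-defined measure on $Y(\R)\times\cY(\Zh)$.

\begin{proposition}\label{prop:limit}
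Let $\phi$ be continuous with compact support on $Y^\circ(\R)\times\cF$, and extend it by zero. Then $\nu_u(\phi)\to\nu(\phi)$ as $\min_j\langle u,D_j\rangle\to\infty$.
\end{proposition}
\begin{proof}
We first show that $\nu_u\to\nu$ vaguely on $Y(\R)\times\cY(\Zh)$. By Lemma \ref{lem:tight} it is enough to consider a sequence along which $\nu_u$ has a vague limit $\nu'$, and to show that $\nu'=\nu$. We may assume that the index $j_i\in J_i$ with $X_{j_i}$ maximal is constant along the sequence.

Fix a compact box $\cB$ on which no $L_i$ vanishes, compact intervals $I_j\subset\R\setminus\{0\}$, and residue classes modulo a multiple $q$ of $\Delta$. Consider the points with
\begin{equation}\label{eq:test}
a\in N\cB,\quad a\equiv a_0,\qquad x_j\in X_jI_j,\quad x_j\equiv b_j\qquad(j\in J'\cup J_0).
\end{equation}
Define
\[ w_p(x')=\prod_{j\in J'}|x_j|_p^{-1}\cdot\vol\{a\in a_0+q\Z_p^d:\ m_i\mid L_i(a)\text{ for all }i\} \]
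and $w=\prod_pw_p$. By Theorem \ref{thm:level} and the product formula, the mass of the points \eqref{eq:test} is
\[ \vol(\cB)\prod_{j\in J_0}\Big(\frac{|I_j|}q+o(1)\Big)\sum_{x'}\frac{w(x')}{\prod_{j\in J'}|x_j|}+o(1), \]
where $x'$ satisfies the conditions in \eqref{eq:test}.

Group the sum by cores. The $x'$ in the given residue class with core $s$ are the integral points of a closed set $\Omega_s\subset\Zh^{J'}$ on which $w$ is constant. This set is defined by a congruence condition at the primes dividing $q\prod s_j$, together with the condition that no other prime divides two coordinates. A proportion $O(1/E)$ of the $x'$ have two coordinates with a common prime factor above $E$. So the contribution of $s$ tends to
\[ \int_{\Omega_s}w\,dx'\cdot\prod_{j\in J'}\int_{I_j}\frac{dx}{|x|}. \]
It is also $O(\delta(s))$, which is summable by Lemma \ref{lem:core}. The $\Omega_s$ partition the residue class up to a null set. By dominated convergence and \eqref{eq:omega}, the mass of the points \eqref{eq:test} therefore tends to the $\nu$-measure of the corresponding set.

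By Lemma \ref{lem:tight}, $\nu'$ has no mass where a real coordinate $x_j$ vanishes. We have thus shown that $\nu'$ and $\nu$ have the same image under the map forgetting the coordinates $x_{j_i}$. For this image, the locus where a coordinate of $x'$ vanishes at some place is a null set. Away from that locus the map is injective, because $x_{j_i}$ is determined by the equations. Hence $\nu'=\nu$.

Now extend $\phi$ to a continuous function $\tilde\phi$ with compact support on $Y(\R)\times\cY(\Zh)$. The set $\cF^E=\prod_{p\le E}\cF_p\times\prod_{p>E}\cY(\Z_p)$ is compact and open, so $\nu_u(\tilde\phi1_{\cF^E})\to\nu(\tilde\phi1_{\cF^E})$. For large $E$, the points of $\cY^*$ in $\cF^E\setminus\cF$ are $E$-bad by Lemma \ref{lem:domain}. They contribute $O(E^{-1/8})$, uniformly in $u$. Letting $E\to\infty$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
We saw in Section \ref{sec:prelim} that $-K_X$ is big. The group $V$ acts properly on $Y^\circ(\R)$ with compact quotient. So there is a continuous, compactly supported function $\zeta\ge0$ on $Y^\circ(\R)$ with $\int_V\zeta(e^{-u}y)\,du=1$ for all $y$.

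On $Y^\circ(\R)\times\cF$ the product $H=\prod_vH_v$ is continuous and positive. For a function $h$ on $(0,\infty)$ and $t\in\R$ put
\[ \phi_t(y)=\zeta(y_\infty)\,\Phi(\pi(y))\,h(e^tH(y)). \]
Lemma \ref{lem:domain} and the homogeneity of $H_\infty$ give
\begin{equation}\label{eq:unfold}
\sum_{P\in U(\Q)}\Phi(P)\,h\Big(\frac{H(P)}B\Big)=2^{-\rho}\int_Ve^{\langle u,\kappa\rangle}\,\nu_u\big(\phi_{\langle u,\kappa\rangle-\log B}\big)\,du .
\end{equation}
Since $|x_j|\ge1$ on $\cY^*$, the integrand vanishes unless $\langle u,D_j\rangle\ge-C$ for all $j$, for a constant $C$. By scaling and the definition of $\alpha(X)$, for every fixed $C'\in\R$ the slice
\begin{equation}\label{eq:slice}
\{u:\ \langle u,\kappa\rangle=M,\ \ \langle u,D_j\rangle\ge C'\text{ for all }j\}
\end{equation}
has volume $(\alpha(X)+o(1))M^{\rho-1}$ with respect to $du/dM$, as $M\to\infty$.

First take $\Phi=1$ and $h=1_{(0,1]}$. The integrand in \eqref{eq:unfold} then vanishes unless $\langle u,\kappa\rangle\le\log B+O(1)$. So Lemma \ref{lem:tight} gives
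\begin{equation}\label{eq:order}
\#\{P\in U(\Q):H(P)\le B\}\ll B(\log B)^{\rho-1}\qquad(B\ge2).
\end{equation}

Next let $h$ be continuous with compact support. Then $\phi_t=0$ for $t$ outside a compact interval. The $\phi_t$ have a common compact support and depend continuously on $t$ in the supremum norm. Hence $\nu_u(\phi_t)$ is bounded, and the convergence in Proposition \ref{prop:limit} is uniform in $t$. The leading term of the volume of \eqref{eq:slice} does not depend on $C'$, so the $u$ for which some $\langle u,D_j\rangle$ is bounded are negligible. Therefore \eqref{eq:unfold}, divided by $B(\log B)^{\rho-1}$, tends to
\[ 2^{-\rho}\alpha(X)\int_\R e^t\nu(\phi_t)\,dt=2^{-\rho}\alpha(X)\int_0^\infty h(x)\,dx\int_{Y^\circ(\R)\times\cF}\zeta(y_\infty)\,\Phi(\pi(y))\,\frac{d\nu(y)}{H(y)} . \]
Apply \eqref{eq:fibre} at each place. The fiber integral is $2^\rho$ at the real place, and it is $(1-1/p)^\rho$ at $p$ by Lemma \ref{lem:domain}. So the limit is
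\[ \alpha(X)\int_0^\infty h(x)\,dx\int_{X(\mathbf A)}\Phi\,d\varpi . \]
It suffices to prove \eqref{eq:manin} for $\Phi\ge0$. Approximate $1_{[\epsilon,1]}$ from above and below by such functions $h$, bound the points of height below $\epsilon B$ by \eqref{eq:order}, and let $\epsilon\to0$.
\end{proof}

\section{Toric vector bundles}

Toric vector bundles supply reduced arrangement varieties of every complexity. Let $X_\Sigma$ be a split smooth projective toric variety over $\Q$, and let $\mathcal E$ be a toric vector bundle of rank $d\ge2$ on it. By \cite{Kly}, $\mathcal E$ is given by a vector space $E$ with a decreasing filtration $E^v(i)$ for each primitive ray generator $v$. We write $\PP(\mathcal E)=\operatorname{Proj}\Sym\mathcal E$. For bundles of rank two and for tangent bundles, the Cox ring computation below is due to Hausen and S\"u\ss\ \cite[Section 5]{HS}.

\begin{proposition}\label{prop:bundle}
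Suppose that $E^v(0)=E$, $\dim E^v(1)\le1$ and $E^v(2)=0$ for every $v$. Then $\PP(\mathcal E)$ is a reduced arrangement variety.
\end{proposition}
\begin{proof}
Write $\Sym E=\Q[a_1,\dots,a_d]$. Let $L_1,\dots,L_r$ be integral generators of the distinct lines among the $E^v(1)$, adding further lines if these do not span $E$.

The Cox ring of $\PP(\mathcal E)$ is the sum, over all $m\ge0$ and all invariant divisors on $X_\Sigma$, of the spaces of invariant sections of the corresponding twists of $\Sym^m\mathcal E$. By Klyachko's description of sections, it is the subring of $\Q[a][x_v^{\pm1}]$ spanned by the elements $F\prod_vx_v^{-i_v}$ in which the form $F$ lies in the $i_v$-th power of the ideal generated by $E^v(1)$ whenever $i_v>0$. The $L_i$ are pairwise coprime. So this ring is generated by the $a_k$, the $x_v$ and the elements
\[ y_i=L_i(a)\Big/\prod_{E^v(1)=\Q L_i}x_v . \]
It is therefore a quotient of a ring $R$ as in \eqref{eq:cox}, in which $J_0$ consists of the rays with $E^v(1)=0$. Both rings are domains of dimension $d+\#\Sigma(1)$, so they are equal.
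\end{proof}

The tangent bundle has $E^v(1)=\Q v$ and satisfies the hypothesis. In our convention $\PP(T_{X_\Sigma})$ is the bundle of lines in the cotangent spaces. Theorem \ref{thm:two} gives the following.

\begin{corollary}
Let $X_\Sigma$ be a split smooth projective toric variety over $\Q$ of dimension $n\ge2$. Then the Manin--Peyre conjecture holds on a dense open subset of its projectivized cotangent bundle. The number of points of height at most $B$ in this subset is asymptotic to $cB(\log B)^{\#\Sigma(1)-n}$, where $c$ is Peyre's constant.
\end{corollary}

\begin{example}
For $X_\Sigma=\PP^n$ one obtains the flag variety $\sum x_iy_i=0$, a case treated in \cite{FMT}. For the permutohedral variety of dimension $n$, the forms $L_i$ are the $2^n-1$ nonempty subset sums of $a_1,\dots,a_n$. Each is a product of three variables, because the rays come in opposite pairs. After eliminating the $a_k$, the Cox ring has $2^n-1-n$ relations, and the power of $\log B$ is $2^{n+1}-2-n$.
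\end{example}

\end{document}
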